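\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{\indent Theorem}[section]
\newtheorem{Prop}[Thm]{\indent Proposition}
\newtheorem{Lem}[Thm]{\indent Lemma}
\newtheorem{Cor}[Thm]{\indent Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{\indent Definition}
\newtheorem{Rem}[Thm]{\indent Remark}
\newtheorem{Ass}[Thm]{\indent Assumption}
\newenvironment{Proof}{{\it Proof.}\quad}{\hfill{\bf q.e.d.}\par\medskip}
\newenvironment{Proofof}[1]{{\it Proof of #1.}\quad}{\hfill{\bf q.e.d.}\par\medskip}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\lambda}
\newcommand{\kb}{\bar{k}}
\newcommand{\Fb}{\bar{F}}
\newcommand{\Kb}{\bar{K}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
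\newcommand{\CO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{On the pure motives attached to Galois representations:
the case of global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that every irreducible $\ell$-adic Galois representation of a global
function field, unramified almost everywhere and with determinant of finite
order, is the realization of a Grothendieck motive. In particular, cuspidal
automorphic representations of $\GL_n$ over such a field have pure motives.
Neither the Tate conjecture nor the standard conjectures are assumed.
\end{abstract}

\noindent {\footnotesize Math.\ Subj.\ Class.\ (2020) numbers: 14C15
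(11F70, 11F80, 11G09, 11R39, 14F20, 14F42)}

\tableofcontents

\section{Introduction}
\label{Intro}

Let $F$ be the function field of a curve $C$ over a finite field $k$. This paper
determines which semisimple $\ell$-adic representations of $\Gal(\Fb/F)$ are
realizations of \emph{Grothendieck motives}, that is, which of them are the
image of an algebraic projector on the cohomology of a smooth projective variety
over $F$, up to a Tate twist. \\

Over $k$ itself, the answer is classical. By Deligne's theorem, the eigenvalues
of Frobenius must be Weil numbers, and by the theorems of Honda and Tate
\cite{Ho,T}, this condition is sufficient. Over $F$, the same condition on the
Frobenius elements at almost all places is necessary. Drinfeld calls the
representations satisfying it \emph{weakly motivic} \cite{Dr3}. Its sufficiency
amounts to the existence of a motive for each irreducible representation
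$\sigma$ with determinant of finite order. By the Langlands correspondence, this
is the same as a motive for each cuspidal automorphic representation $\pi$ of
$\GL_n$ with central character of finite order. For the conjectural picture, see
the introduction of \cite{L3}, as well as \cite{Dr3} and
\cite[Sect.~12.2.4]{VL}. \\

Let us recall what geometry has provided so far. If $n = 2$ and $\pi$ has a
Steinberg component, then $\sigma$ is found in the Jacobian of a Drinfeld modular
curve \cite{Dr1}. For general $n$, and under stronger conditions of square
integrability, it is found in the projective varieties of Laumon, Rapoport and
Stuhler \cite{LRS}, on which the Hecke algebra acts. Such local conditions
exclude, for instance, all everywhere unramified $\sigma$ of dimension
$n \ge 2$. The general case of the Langlands correspondence is due to Drinfeld
\cite{Dr2} for $n = 2$ and to L.~Lafforgue \cite{L2} for all $n$. They show that
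$\sigma \boxtimes \sigma^\vee$ is, up to a twist, a constituent of the
cohomology of a compactified stack of \emph{shtukas} over $C \times C$. Thus a
twist of $\sigma$ \emph{occurs in} the cohomology of a smooth projective
variety. The Tate conjecture, together with semisimplicity, would then supply an
algebraic projector. To our knowledge, no unconditional construction of such a
projector is in the literature. \\

The difficulty comes from the boundary. It contributes other constituents
$A \boxtimes B$, with $A$ and $B$ of dimension less than $n$. Hecke
correspondences and partial Frobenius morphisms extend to the compactification
only by taking closures. The closures need not satisfy the relations which hold
in the interior, and we have no control of their eigenvalues on the
$A \boxtimes B$. \\

Our strategy is to leave these eigenvalues unknown. Integrate the second variable
over $C$ against a character $\CL$ of finite order. This replaces
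$A \boxtimes B$ by
\[
A \otimes H^1(C_{\kb} , B \otimes \CL) \; ,
\]
and turns the partial Frobenius into an \emph{endomorphism} of a Chow motive over
$F$. Its eigenvalues are the inverse zeros of the $L$-functions of the
$B \otimes \CL$, multiplied by unknown constants which do not depend on $\CL$.
For a suitable $\CL$, the $L$-function of $\sigma^\vee \otimes \CL$ has a simple
zero which is shared by none of the others, even after rescaling by these
constants. The corresponding eigenspace is a twist of $\sigma$, and the projector
onto it is a polynomial in an algebraic correspondence. \\

Section~\ref{2} turns this into a general criterion (Theorem~\ref{2Main}). It
uses the Chow weight structure of Bondarko and H\'ebert \cite{Bo,He} to keep all
motives pure. The simple zero is obtained by Katz's method of moments \cite{Ka}
and a theorem of Guralnick and Tiep \cite{GT}. Section~\ref{3} states the main
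results, Theorems~\ref{3Main1} and \ref{3Main2}, and their corollaries. In
Section~\ref{4}, we deduce from Lafforgue's results on shtukas that the criterion
applies. His smooth compactifications require a level without multiplicities. We
therefore work over a Galois cover of $C$, and descend by adding the Galois group
to the algebra of correspondences. \\

Our projectors are idempotent modulo homological equivalence, simultaneously for
all $\ell$ different from the characteristic. We do not lift them to rational
equivalence. \\

{\bf Notation and conventions}: The field $k$ has $q$ elements and characteristic
$p$, and $k_a \subset \kb$ is its extension of degree $a$. The curve $C$ is
smooth, projective and geometrically connected over $k$. We put
\[
\Gamma := \Gal(\Fb / F\kb) \; .
\]
The letter $\lambda$ denotes a finite place of $\Qb$ not dividing $p$, and
$\Ql \supset \Qb$ the corresponding algebraic closure of $\BQ_\ell$. A
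\emph{unit} is a $\lambda$-adic unit. A \emph{$\lambda$-adic representation} of
$\Gal(\Fb/F)$ is continuous, finite-dimensional, defined over a finite extension
of $\BQ_\ell$, and unramified almost everywhere. It is \emph{geometrically
irreducible} if it is irreducible under $\Gamma$. An irreducible representation
of $\Gamma$ is \emph{arithmetic} if it extends to a $\lambda$-adic representation
of $\Gal(\Fb/Fk_a)$ for some $a$. Frobenius elements are geometric. For a unit
$c$, we write $c^{\deg}$ for the character of the Galois group of the constant
field sending Frobenius to $c$. A \emph{Weil $q$-number} is an element
$\beta \in \Qb$ such that $q^m \beta$ is an algebraic integer for some $m$, and
all complex absolute values of $\beta$ equal $q^{w/2}$, for one integer $w$.

\section{A criterion for a Galois representation to be motivic}
\label{2}

For $X$ smooth and projective over a field, write $H_\lambda(X)$, or just $H(X)$,
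for its geometric cohomology with coefficients in $\Ql$, in all degrees.
Correspondences are of degree zero and have coefficients in $\Qb$.

\begin{Def} \label{2A}
A \emph{Grothendieck motive} over $F$ is a triple $M = (X,e,m)$, where $X$ is
smooth and projective over $F$, $m$ is an integer, and $e$ is an algebraic
correspondence on $X$ which is idempotent on $H_\lambda(X)$ for every $\lambda$.
Its \emph{realizations} are the graded Galois modules
$H_\lambda(M) := e H_\lambda(X)(m)[2m]$.
\end{Def}

We may replace $F$ by its perfect closure $L$ in this definition. Indeed, a
sufficiently high Frobenius twist of a smooth projective $L$-variety descends to
$F$, and Chow groups with rational coefficients are invariant under universal
homeomorphisms.

\begin{Lem} \label{2B}
Let $\Theta$ be an algebraic correspondence on a smooth projective variety $X$
over $F$. \\[0.1cm]
(a)~The characteristic polynomial of $\Theta$ on $H^i_\lambda(X)$ lies in
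$\Qb[T]$ and is independent of $\lambda$. For almost all places $x$, so is that
of the product of $\Theta$ with any power of the Frobenius at $x$. \\[0.1cm]
(b)~For $\mu \in \Qb$, there is a Grothendieck motive whose realization is, for
every $\lambda$, the generalized $\mu$-eigenspace of $\Theta$ on $H_\lambda(X)$.
\end{Lem}

\begin{Proof}
Spread out $X$ and $\Theta$, and specialize to a closed point. Over a finite
field, the trace of an algebraic cycle on each $H^i$ is rational and independent
of $\ell$ \cite[Thm.~2]{KM}. Applying this to the cycles occurring in the powers
of our operators, we get (a). By (a), one polynomial in $\Theta$ with
coefficients in $\Qb$ is the required projector for all $\lambda$.
\end{Proof}

Consider the curve $C_L$, and the $L$-morphism $\Fr : C_L \to C_L$ obtained by
base change from the $q$-Frobenius of $C$. Let $K$ be the perfect closure of the
function field of $C_L$. Then $\Fr$ induces an automorphism $\varphi$ of the
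spectrum of $K$. The field $K$ contains two copies of $F$: the \emph{first} lies
in $L$, and the \emph{second} consists of the functions coming from $C$. They
define a surjection
\[
\Pi := \Gal(\Kb / K\kb) \longrightarrow \Gamma \times \Gamma \; .
\]
The kernel $\Pi_2$ of its first component is the absolute Galois group of the
function field of $C_{\Fb}$.

Fix a geometrically irreducible $\lambda$-adic representation $B_0$ of
$\Gal(\Fb/F)$, and view it over $K$ through the second copy of $F$. Since $B_0$
is defined over $k$, it comes with an isomorphism $\varphi^* B_0 \cong B_0$.

Let $X$ be smooth and projective over $K$. The module $H(X)$ is semisimple under
$\Pi$ \cite[Thm.~3.4.1~(iii)]{De}, hence also under $\Pi_2$. Define
\[
\Omega(X) := \Hom_{\Pi_2} \bigl( B_0 , H(X) \bigr) \; .
\]
This is a representation of $\Pi / \Pi_2 = \Gamma$. Suppose given an algebraic
correspondence from $\varphi^* X$ to $X$. It induces a map
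\[
\Phi : \varphi^* H(X) \longrightarrow H(X) \; ,
\]
and therefore a $\Gamma$-linear endomorphism $\Phi_\Omega$ of $\Omega(X)$. We do
not require $\Phi$ to be invertible.

\begin{Ass} \label{2C}
(i)~Every irreducible $\Pi_2$-constituent of the image of $\Phi$ comes, through
the second projection, from an arithmetic representation of $\Gamma$. \\[0.1cm]
(ii)~The sum $A_0$ of the generalized eigenspaces of $\Phi_\Omega$ for the unit
eigenvalues is an irreducible representation of $\Gamma$.
\end{Ass}

By (ii), $\Phi_\Omega$ has just one unit eigenvalue, which we call $c_0$.

\begin{Thm} \label{2Main}
Under Assumption~\ref{2C}, there is a Grothendieck motive $M$ over $F$ such that
$H_\lambda(M) \cong A_0$ as representations of $\Gamma$.
\end{Thm}

The proof rests on the following statement about zeros of $L$-functions. Let
$\nu \ge 5$ be a prime dividing $q-1$, and $\chi$ a character of $k^*$ of order
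$\nu$. For a non-zero rational function $g$ on $C_{k_a}$, denote by $\CL_g$ the
Kummer sheaf attached to $\chi$ and $g$, extended by zero across the divisor of
$g$.

\begin{Prop} \label{2D}
Let $j: U \hookrightarrow C$ be an open subset with $U(k) \ne \emptyset$. Let
$B_0, \ldots, B_s$ be geometrically irreducible lisse $\Ql$-sheaves on $U$, such
that no $B_i$ with $i \ge 1$ is geometrically isomorphic to $B_0$. Let $\Sigma$
be a finite set of units. Then there are an integer $a \ge 1$, a function $g$ on
$C_{k_a}$ and a unit $\theta$ with the following properties. \\[0.1cm]
(a)~The divisor of $g$ is non-zero, is supported in $U$, and has multiplicities
prime to $\nu$. In particular, the cohomology of $j_* B_i \otimes \CL_g$ on
$C_{\kb}$ is concentrated in degree one. \\[0.1cm]
(b)~$\theta$ is a simple eigenvalue of the Frobenius of $k_a$ on
$H^1(C_{\kb}, j_* B_0 \otimes \CL_g)$. \\[0.1cm]
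(c)~$\theta$ is not an eigenvalue of this Frobenius on
$H^1(C_{\kb}, j_* B_i \otimes \CL_g)$ for $i \ge 1$, and
$\theta^\nu \ne c^{a\nu}$ for all $c \in \Sigma$.
\end{Prop}

\begin{Proof}
Fix $\infty \in U(k)$, and an integer $m$ prime to $\nu$ with
$m \ge 2\,{\rm genus}(C) + 8$. Let $\BA$ be the affine space
$H^0(C,\CO(m\infty))$. The functions with a pole of order exactly $m$, and with
$m$ distinct zeros all lying in $U$, form an open subset $\BA^\circ$. It is
non-empty by Bertini's theorem. Its elements satisfy (a); note that
$B_i \otimes \CL_g$ has no inertia invariants at $\infty$. The groups
$H^1(C_{\kb}, j_* B_i \otimes \CL_g)$ are the stalks of a sheaf $\tau_i$ on
$\BA^\circ$. The singular locus is finite \'etale over $\BA^\circ$ and the Swan
conductors are constant, so $\tau_i$ is lisse \cite{La}. By the
Euler--Poincar\'e formula, its rank is at least $m - 1 \ge 5$.

Let $\CG$ be the geometric monodromy group of $\bigoplus_i \tau_i$. We claim that
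\begin{equation} \label{eq1}
\SL(\tau_0) \times \{ 1 \} \times \ldots \times \{ 1 \} \subset \CG \; .
\end{equation}
To prove this, we may twist the $B_i$ by characters $c^{\deg}$, and assume them
pure of weight zero \cite[Thm.~VII.6]{L2}. Then $\tau_i$ is pure of weight one,
and $\CG^0$ is semisimple \cite[3.2.3, 3.4.1, 1.3.9]{De}. Identify $\Ql$ with
$\BC$. Put $Q = q^a$, let $b_i$ be the trace function of $j_* B_i$ on $C(k_a)$,
and $\chi_a$ the composition of $\chi$ with the norm, with $\chi_a(0) = 0$. The
$b_i$ are bounded independently of $a$, and
\begin{equation} \label{eq2}
\sum_x |b_i(x)|^2 = Q + O(Q^{1/2}) \; , \qquad
\sum_x b_0(x) \overline{b_i(x)} = O(Q^{1/2}) \quad (i \ge 1) \; .
\end{equation}
Up to sign, the trace function of $\tau_i$ is
\[
t_i(g) := \sum_{x \in C(k_a) - \{ \infty \}} b_i(x) \chi_a(g(x)) \; .
\]
This expression makes sense for all $g \in \BA(k_a)$. For a lisse sheaf of weight
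zero on $\BA^\circ$, the trace formula shows that the dimension of the geometric
invariants is the upper limit, as $a \to \infty$, of the absolute value of the
mean of the trace function over $\BA^\circ(k_a)$. We apply this to
$Q^{-4}|t_0|^8$ and $Q^{-2}|t_0 t_i|^2$. These functions are non-negative, so
their means over the whole of $\BA(k_a)$ give upper bounds.

By our choice of $m$, the values of $g \in \BA(k_a)$ at up to eight distinct
points of $C(k_a) - \{\infty\}$ are independent and uniformly distributed. Since
$\nu \ge 5$, it follows that for $u \le 4$, the mean of
\[
\prod_{v=1}^u \chi_a(g(x_v)) \overline{\chi_a(g(y_v))}
\]
vanishes unless $(y_v)$ is a permutation of $(x_v)$. In that case, it equals
$(1-Q^{-1})^e$, where $e$ is the number of distinct $x_v$. Expanding and using
(\ref{eq2}), we find
\begin{align*}
{\rm mean} \, |t_0|^8 & \le 24 \Bigl( \sum_x |b_0(x)|^2 \Bigr)^4
 = (24 + o(1)) \, Q^4 \; , \\
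{\rm mean} \, |t_0 t_i|^2 & \le \sum_x |b_0(x)|^2 \sum_x |b_i(x)|^2
 + \Bigl| \sum_x b_0(x) \overline{b_i(x)} \Bigr|^2 = (1 + o(1)) \, Q^2
\end{align*}
for $i \ge 1$. Hence
\begin{equation} \label{eq3}
\dim \End_\CG(\tau_0^{\otimes 4}) \le 24 \; , \qquad
\dim \Hom_\CG(\End \tau_0 , \End \tau_i) \le 1 \quad (i \ge 1) \; .
\end{equation}
By \cite[Thm.~1.4]{GT}, if $\dim V \ge 5$, a closed subgroup of $\GL(V)$ with
reductive neutral component, whose commutant on $V^{\otimes 4}$ has dimension at
most $24$, contains $\SL(V)$. Therefore the Lie algebra of $\CG$ has a unique
simple ideal $\mathfrak{s}$ acting non-trivially on $\tau_0$, and $\mathfrak{s}$
maps isomorphically to $\mathfrak{sl}(\tau_0)$. Suppose that $\mathfrak{s}$ acts
non-trivially on $\tau_i$ for some $i \ge 1$. Then $\End \tau_0$ and
$\End \tau_i$ both contain the trivial $\CG$-module and the $\CG$-module
$\mathfrak{s}$. This contradicts (\ref{eq3}), and (\ref{eq1}) follows.

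Return to the original sheaves $B_i$. Let $\pi_1(\BA^\circ)$ act on the sum of
the $\tau_i$ and of the characters $c^{\deg}$, $c \in \Sigma$. For an element of
$\prod_i \GL(\tau_i) \times \prod_c \GL_1$, let $P_i$ be its characteristic
polynomial on $\tau_i$, and $z_c$ its component of index $c$. Consider the
polynomial class function
\[
\Delta := \disc(P_0) \cdot \prod_{i \ge 1} \Res(P_0,P_i) \cdot
\prod_{c \in \Sigma} \Res(P_0 , T^\nu - z_c^\nu) \; .
\]
It does not vanish at $(\gamma,1,\ldots,1)$ if $\gamma \in \SL(\tau_0)$ has
distinct eigenvalues, none of which is a $\nu$-th root of unity. By (\ref{eq1}),
it does not vanish identically on $\pi_1(\BA^\circ)$. By Chebotarev's theorem, it
is non-zero at the Frobenius of some closed point $g$ of $\BA^\circ$. Take for
$a$ the degree of $g$, and for $\theta$ any root of $P_0$.
\end{Proof}

We shall use the categories $DM(T)$ of constructible Beilinson motives with
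coefficients in $\Qb$, for $T$ of finite type over $L$ \cite{CD1}, and their
$\lambda$-adic realization, which commutes with the six operations \cite{CD2}.
Finite universal homeomorphisms induce equivalences of these categories. Let
$CHM(T)$ be the heart of the Chow weight structure. We need the following facts
\cite{Bo,He,J}.
\begin{enumerate}
\item[(W1)] $CHM(L)$ is the category of Chow motives over $L$. If $T$ is regular,
the unit object lies in $CHM(T)$.
\item[(W2)] The categories $CHM$ are preserved by proper direct images, and by
inverse images under \'etale maps and finite universal homeomorphisms. Membership
in $CHM(T)$ is Zariski local on $T$.
\item[(W3)] For an open immersion $j : V \hookrightarrow T$, the functor
$j^*: CHM(T) \to CHM(V)$ is full and essentially surjective.
\end{enumerate}
For (W3), see also \cite[Sect.~1]{W}. If $i$ is the complementary immersion, an
extension of $M$ is glued from a weight filtration of $i^* j_* M$, and morphisms
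$M_1 \to M_2$ extend because $\Hom(i^* M_1, i^! M_2[1]) = 0$.

\medskip

\begin{Proofof}{Theorem~\ref{2Main}}
\emph{Step 1: extension to the complete curve.}
Spread out $X$ to a smooth projective morphism $f$ over a regular curve $V'$,
which maps by a finite universal homeomorphism to a dense open subset $V$ of
$C_L$. The direct image of the unit object is an object of $CHM(V)$. By (W3), it
extends to an object $\CK$ of $CHM(C_L)$. Our correspondence spreads out over a
dense open subset, and by (W2) and (W3) it extends to a morphism
\[
\Phi : \Fr^* \CK \longrightarrow \CK \; .
\]
We fix these choices, and keep the same letters for the realizations on
$C_{\Fb}$.

\emph{Step 2: the constituents of $\CK$.}
Filter the perverse cohomology sheaves of $\CK$ on $C_{\Fb}$ by their socle
filtrations, and let $P$ be the sum of all graded pieces. The construction is
functorial, and $\Fr^*$ is an exact equivalence. Thus $P$ is a semisimple
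perverse sheaf, equivariant under $\Gamma$, with a compatible morphism
$\Phi: \Fr^* P \to P$. Write
\[
P = P^{\rm ar} \oplus P' \oplus P'' \; .
\]
Here, $P^{\rm ar}$ collects the middle extensions of arithmetic representations
of $\Gamma$, and the skyscraper sheaves at points of $C(\kb)$. The summand $P'$
collects the other constituents of full support, and $P''$ the other skyscraper
sheaves. This decomposition is respected by $\Gamma$ and $\Phi$.

The morphism $\Phi$ vanishes on $P'$, since it does so at the generic point by
Assumption~\ref{2C}~(i). It is nilpotent on $P''$, since the support of $P''$ is
finite, while the points of $C(\Fb) - C(\kb)$ have infinite orbits under $\Fr$.

Let $B_0, B_1, \ldots, B_s$ be the distinct arithmetic representations, and
$z_1, \ldots, z_t$ the points, occurring in $P^{\rm ar}$. Choose a dense open
subset $j: U \hookrightarrow C$ on which the $B_i$ are lisse, which avoids the
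$z_l$, and whose $\kb$-points lie in $V$. Choose a prime $\nu \ge 5$ different
from $p$. Finally, choose $r \ge 1$ such that the $B_i$ and the $z_l$ are defined
over $k_r$, such that $U(k_r) \ne \emptyset$, and such that $\nu$ divides
$q^r - 1$. Fix models of the $B_i$ over $k_r$, using the given one for $B_0$.
Then
\[
P^{\rm ar} = \bigoplus_i \, j_* B_i[1] \otimes E_i \; \oplus \;
\bigoplus_l \, \delta_{z_l} \otimes E'_l \; ,
\]
for representations $E_i$, $E'_l$ of $\Gamma$. The $r$-th iterate of $\Phi$ is
the tensor product of the Frobenius isomorphisms of the $B_i$ and $\delta_{z_l}$
with $\Gamma$-linear endomorphisms $u_i$ of $E_i$ and $u'_l$ of $E'_l$. The pair
$(E_0,u_0)$ is the graded object of $(\Omega(X),\Phi_\Omega^r)$ for some
filtration. By Assumption~\ref{2C}~(ii), the only unit eigenvalue of $u_0$ is
$c_0^r$, and its generalized eigenspace is $A_0$.

\emph{Step 3: choice of the twist.}
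Apply Proposition~\ref{2D} over the field $k_r$. The distinguished sheaf is
$B_0 \otimes (c_0^r)^{\deg}$. The other sheaves are the $B_i \otimes c^{\deg}$,
for $i \ge 1$ and $c$ a unit eigenvalue of $u_i$. The set $\Sigma$ consists of
the unit eigenvalues of the $u'_l$. We obtain a multiple $a$ of $r$, a function
$g$ on $C_{k_a}$, and a unit $\theta$.

The $a$-th iterate of $\Phi$ and the Frobenius isomorphism of $\CL_g$ define a
$\Gamma$-linear endomorphism $\Theta_a$ of
\[
\mathcal{H} := H^* \bigl( C_{\Fb} , \CK \otimes \CL_g \bigr) \; ,
\]
and likewise with $P$ in place of $\CK$. Let us determine the generalized
$\theta$-eigenspace for $P$. The summands $P'$ and $P''$ only give the eigenvalue
zero. On
\[
H^1 \bigl( C_{\kb} , j_* B_i \otimes \CL_g \bigr) \otimes E_i \; ,
\]
the operator is the tensor product of the Frobenius of $k_a$, whose eigenvalues
are units, with $u_i^{a/r}$. On the contribution of $z_l$, it is
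$(u'_l)^{a/r}$ times a $\nu$-th root of unity. Since $\theta$ is a unit, only the
unit eigenvalues of the $u_i$ and $u'_l$ matter. By Proposition~\ref{2D}~(b) and
(c), the generalized $\theta$-eigenspace is the tensor product of $A_0$ with a
line on which $\Gamma$ acts trivially. As $A_0$ is irreducible, it comes from a
single graded piece and a single cohomological degree. Taking generalized
eigenspaces is exact, so
\begin{equation} \label{eq4}
\text{the generalized $\theta$-eigenspace of $\Theta_a$ on $\mathcal{H}$ is
isomorphic to $A_0$.}
\end{equation}

\emph{Step 4: the motive.}
Let $D$ be the smooth projective curve with function field $Fk_a(g^{1/\nu})$,
regarded as a $k$-scheme, and $\varpi : D_L \to C_L$ the projection. We claim that
$\varpi^* \CK$ lies in $CHM(D_L)$. By (W2), this can be checked locally, and it
holds where $\varpi$ is \'etale. The branch points lie in $V$. Over $V$, the
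object $\varpi^* \CK$ becomes the motive of a smooth projective scheme over a
regular curve, namely a base change of $f$, after a finite universal
homeomorphism. The claim follows from (W1) and (W2).

The direct image of $\varpi^* \CK$ to $L$ is therefore a Chow motive. The
$q$-Frobenius of $D$ lifts that of $C$. Together with $\Phi$, it defines an
endomorphism $\Theta$ of this Chow motive, which commutes with the Galois group
of $D$ over $C_{k_a}$. Pass to the direct factor on which this group acts by the
character defining $\CL_g$. As a representation of $\Gamma$, its realization is a
sum of $a$ terms, indexed by the components of $D_{\kb}$. One of them is
$\mathcal{H}$. The endomorphism $\Theta$ permutes the terms cyclically, and
$\Theta^a$ acts on $\mathcal{H}$ as $\Theta_a$.

Choose $\mu$ with $\mu^a = \theta$. Since $\theta \ne 0$, the projection to
$\mathcal{H}$ maps the generalized $\mu$-eigenspace of $\Theta$ isomorphically
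onto the generalized $\theta$-eigenspace of $\Theta_a$. By Lemma~\ref{2B}, $\mu$
is algebraic, and its generalized eigenspace is the realization of a Grothendieck
motive. We conclude by (\ref{eq4}).
\end{Proofof}

\section{Statement of the main results}
\label{3}

The following two results hold in every characteristic, every rank and for
arbitrary ramification. They will be proved in Section~\ref{4}.

\begin{Thm} \label{3Main1}
Let $\sigma$ be an irreducible $\lambda$-adic representation of $\Gal(\Fb/F)$
whose determinant has finite order. Then there is a Grothendieck motive
$M(\sigma)$ over $F$, with realizations concentrated in degree zero, such that
\[
H_\lambda(M(\sigma)) \cong \sigma \; .
\]
For every other place $\lambda'$ not dividing $p$, the realization
$H_{\lambda'}(M(\sigma))$ is the $\lambda'$-adic companion of $\sigma$.
\end{Thm}

Recall that the companion is the irreducible $\lambda'$-adic representation with
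the same Frobenius polynomials as $\sigma$ \cite[Thm.~VII.6]{L2}.

\begin{Thm} \label{3Main2}
A semisimple $\lambda$-adic representation of $\Gal(\Fb/F)$ is the realization of
a Grothendieck motive if and only if, for almost all places $x$, the eigenvalues
of the Frobenius at $x$ are Weil $q^{\deg x}$-numbers.
\end{Thm}

Fix an embedding of $\Qb$ into $\BC$.

\begin{Cor} \label{3A}
Let $\pi$ be a cuspidal automorphic representation of $\GL_n$ over $F$ whose
central character has finite order. There is a Grothendieck motive $M(\pi)$ over
$F$ whose $\lambda$-adic realization is the Langlands parameter of $\pi$, for
every $\lambda$. In particular, $M(\pi)$ has rank $n$, and its local $L$-factors
and $\varepsilon$-factors are those of $\pi$ at all places.
\end{Cor}

\begin{Proof}
Combine Theorem~\ref{3Main1} with the Langlands correspondence and its local
compatibility \cite[Thm.~VI.9, Cor.~VII.5]{L2}.
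\end{Proof}

\begin{Cor} \label{3B}
Let $Z$ be a separated scheme of finite type over $F$. Every irreducible
subquotient of $H^i_c(Z_{\Fb},\Ql)$ is the realization of a Grothendieck motive.
Hence so is the semisimplification of $H^i_c(Z_{\Fb},\Ql)$.
\end{Cor}

\begin{Proof}
At almost all places, the eigenvalues of Frobenius are Weil numbers
\cite[Sect.~3.3]{De}. Apply Theorem~\ref{3Main2}.
\end{Proof}

\begin{Rem} \label{3C}
(a)~The projector defining $M(\sigma)$ involves finitely many cycles. It thus has
coefficients in a number field, which we do not control. \\[0.1cm]
(b)~Theorem~\ref{3Main2} concerns the essential image of the realization functor.
Its fullness is the Tate conjecture over $F$, which we do not address. In
particular, we do not prove that $M(\sigma)$ is unique. Nor do we prove, for $Z$
smooth and projective, that the motives of Corollary~\ref{3B} are direct factors
of the motive of $Z$.
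\end{Rem}

\section{Proof of the main results}
\label{4}

We begin with two lemmas. The first is the form in which the theory of Honda and
Tate will be used; it is well known.

\begin{Lem} \label{4A}
For every Weil $q$-number $\beta$, there is a Grothendieck motive whose
realizations are the character $\beta^{\deg}$.
\end{Lem}

\begin{Proof}
After a Tate twist, $\beta$ is an algebraic integer of weight $w \ge 1$. A $w$-th
root $\gamma$ of $\beta$ is an algebraic integer of weight one. It is an
eigenvalue of Frobenius on the $H^1$ of an Abelian variety $J$ over $k$
\cite{Ho}. By \cite{T}, the algebra $\End(J) \otimes \Qb$ contains an idempotent
of rank one on $H^1$, whose image lies in the $\gamma$-eigenspace. Take the
$w$-th tensor power of the motive it defines.
\end{Proof}

Until the end of the proof of Proposition~\ref{4F}, $\sigma$ is a geometrically
irreducible $\lambda$-adic representation of dimension $n \ge 2$, with
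determinant of finite order.

\begin{Lem} \label{4B}
There is a finite Galois extension $F'$ of $F$ with constant field $k$, such that
the restriction $\sigma'$ of $\sigma$ to $F'$ is geometrically irreducible, and
all inertia groups of $F'$ act unipotently on $\sigma'$.
\end{Lem}

\begin{Proof}
For each place $x$ where $\sigma$ ramifies, Grothendieck's monodromy theorem
gives a finite Galois extension $E_x$ of $F_x$ over which inertia is unipotent.
Choose an odd prime $m$ exceeding the degrees of all $E_x$, and two places $y_1$,
$y_2$ where $\sigma$ is unramified. By weak approximation and Krasner's lemma,
there is a separable polynomial of degree $m$ over $F$ defining the following
local algebras: at each $x$, the product of $E_x$ and copies of $F_x$; at $y_1$,
a totally ramified field; at $y_2$, the product of a ramified quadratic field and
copies of $F_{y_2}$. Let $F'$ be its splitting field.

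The image of $\Gamma$ in $\mathfrak{S}_m$ is transitive and contains a
transposition. As $m$ is prime, it is the whole of $\mathfrak{S}_m$. So $F'$ has
constant field $k$. Let $\Gamma'$ be the kernel of $\Gamma \to \mathfrak{S}_m$.
The quotient of the Zariski closure of $\sigma(\Gamma)$ by that of
$\sigma(\Gamma')$ is a quotient of $\mathfrak{S}_m$ in which inertia at $y_2$
becomes trivial. Transpositions generate $\mathfrak{S}_m$, so the two closures
are equal.
\end{Proof}

Fix such an $F'$. Let $C'$ be its curve, $G := \Gal(F'/F) = \Gamma/\Gamma'$, and
$N \subset C'$ the reduced divisor of the places where $\sigma'$ ramifies. It is
stable under $G$. Let $K'$ be the perfect closure of the function field of
$C' \times_k C'$. This is a Galois extension of $K$ with group $G \times G$. The
corresponding subgroup $\Pi'$ of $\Pi$ is the inverse image of
$\Gamma' \times \Gamma'$.

Let $S^d$ be the fibre over $K'$ of the stack of shtukas on $C'$ of rank $n$,
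degree $d$ and level $N$ \cite[Chap.~I]{L2}. An idele $\xi$ of degree one
identifies $S^d$ with $S^{d+n}$, and we write
\[
S = \coprod_{0 \le d < n} S^d
\]
for the quotient of $\coprod_d S^d$ by $\xi^{\mathbb{Z}}$. This is a smooth
Deligne--Mumford stack of dimension $2n-2$. It is the increasing union of open
substacks $S^{\le P}$ of finite type, indexed by polygons $P$. It carries the
following operators.
\begin{enumerate}
\item[(1)] The Hecke algebra of level $N$ acts by finite \'etale correspondences.
\item[(2)] There are the projectors onto the open and closed parts $S^d$.
\item[(3)] The group $G$ acts on each $S^d$ by transport of structure, above its
diagonal action on $C' \times_k C'$.
\item[(4)] The partial Frobenius in the second variable is a finite universal
homeomorphism $S \to \varphi^* S$.
\end{enumerate}

\begin{Def}[{cmp.\ \cite[D\'ef.~VI.14]{L2}}] \label{4C}
A representation of $\Pi'$ is \emph{negligible} if all its irreducible
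constituents are of the form $A \boxtimes B$, for arithmetic representations $A$
and $B$ of $\Gamma'$ of dimension less than $n$. A representation of $\Pi$ is
negligible if its restriction to $\Pi'$ is.
\end{Def}

For a stack over $K'$, write $H'$ and $H'_c$ for its geometric cohomology. We keep
the letters $H$ and $H_c$ for the cohomology of the same stack regarded over $K$.
Thus $H$ is induced from $H'$. The next theorem collects what we take from
Lafforgue's work on shtukas. It is in (a) that we need $N$ to be without
multiplicities.

\begin{Thm}[{L.~Lafforgue \cite[Sect.~III.3, VI.2, VI.3]{L2}}] \label{4D}
Let $P$ be sufficiently convex. \\[0.1cm]
(a)~$S^{\le P}$ is a dense open substack of an algebraic stack $Y$ with finite
diagonal, which is smooth and proper over $K'$. The cohomology of
$Y - S^{\le P}$ is negligible. \\[0.1cm]
(b)~The map $H'_c(S^{\le P}) \to H'_c(S)$ has negligible kernel and cokernel.
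\\[0.1cm]
(c)~$H'_c(S)$ has a finite filtration, stable under $\Pi'$ and the Hecke algebra,
whose graded pieces are, apart from negligible ones, the modules
\[
\pi^N \otimes (\sigma_\pi \boxtimes \sigma_\pi^\vee) \; ,
\]
each occurring once. Here, $\pi$ runs through the cuspidal automorphic
representations of $\GL_n$ over $F'$ whose central character is trivial on $\xi$,
$\pi^N$ is the space of vectors fixed by the principal congruence subgroup of
level $N$, and $\sigma_\pi$ is the Langlands parameter.
\end{Thm}

Tate twists do not appear, since $\Pi'$ fixes $\kb$. For cohomology, cycle
classes and Poincar\'e duality on these stacks, see \cite[App.~A]{L2}. If
$\sigma$ is unramified everywhere, one can take $F' = F$ and $N = \emptyset$, and
$Y$ is then the compactification of \cite{L1}.

From now on, regard $S$ and $Y$ over $K$. By \cite[Thm.~2.7]{EHKV} and \cite{dJ},
there is a proper, surjective and generically finite morphism $h : X \to Y$, with
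$X$ smooth and projective over $K$. Divide $h_*$ by the degree of $h$ on each
connected component of $Y$, so that $h_* h^*$ is the identity. In particular,
$H(Y)$ is a direct factor of $H(X)$, and is semisimple under $\Pi$.

Let $E \subset H(Y)$ be the sum of the irreducible subrepresentations which are
not negligible. By Theorem~\ref{4D}~(a), (b) and duality, all arrows in the
commutative square
\begin{equation} \label{eq5}
\begin{array}{ccc}
H_c(S^{\le P}) & \longrightarrow & H(Y) \\
\downarrow & & \downarrow \\
H_c(S) & \longrightarrow & H(S^{\le P})
\end{array}
\end{equation}
are isomorphisms in the quotient category by the negligible representations.
Morphisms in this quotient between semisimple modules without negligible
constituents are ordinary morphisms. Hence the operators (1)--(3) act on $E$. Let
$\CA$ be the $\Qb$-algebra they generate. Likewise, the operator (4) gives an
isomorphism $\psi: \varphi^* E \to E$.

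\begin{Lem} \label{4E}
For every $\alpha \in \CA$, there is a $\Pi$-linear map
$\Psi : \varphi^* H(Y) \to H(Y)$ which restricts to $\alpha \psi$ on
$\varphi^* E$, and such that $h^* \Psi h_*$ is induced by an algebraic
correspondence from $\varphi^* X$ to $X$.
\end{Lem}

\begin{Proof}
Since $h_* h^*$ is the identity, it is enough to treat each of the operators
(1)--(4) separately, and then to take compositions and linear combinations. Each
is given by a cycle $Z$ on $S \times_K S$, or on $\varphi^* S \times_K S$, which
is finite over both factors. Restrict $Z$ to the product of the truncations, and
let $\bar{Z}$ be its closure in the product of the compactifications. Let $Z$ act
at the lower left corner of (\ref{eq5}), and $\bar{Z}$ at the upper right corner.
The two resulting maps from the upper left to the lower right corner agree, since
both are defined by the class of the restriction of $Z$. So $\bar{Z}$ and $Z$
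induce the same operator on $E$.

Up to the normalizing factors, $h^* \bar{Z} h_*$ is induced by the inverse image
of the class of $\bar{Z}$ under $h \times h$. This is a representable morphism of
smooth stacks, so the inverse image is the class of an algebraic cycle \cite{Kr}.
\end{Proof}

We now use the notation of Section~\ref{2} with $B_0 := \sigma^\vee$. Since
$\sigma'$ is irreducible of dimension $n$ under $\Gamma'$, negligible
representations do not contain $B_0$. Therefore
\[
\Omega := \Hom_{\Pi_2} \bigl( \sigma^\vee , H(Y) \bigr)
= \Hom_{\Pi_2} \bigl( \sigma^\vee , E \bigr) \; .
\]

\begin{Prop} \label{4F}
The representation $\Omega$ of $\Gamma$ has $\sigma$ as a direct factor, and the
map $\CA \otimes_{\Qb} \Ql \to \End_\Gamma(\Omega)$ is surjective.
\end{Prop}

\begin{Proof}
Put $W := \Hom_{\Pi'}(\sigma' \boxtimes \sigma'^\vee , H'(Y))$. The operators (1)
and (2) are $K'$-linear, and act on $W$. Let us first show that $W \ne 0$, and
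that they generate $\End(W)$.

By Theorem~\ref{4D}, the composition factors of the Hecke module $W$ are the
$\pi^N$ for which $\sigma_\pi \cong \sigma'$ on $\Gamma'$, each with multiplicity
one. By the Langlands correspondence, there are exactly $n$ such $\pi$ with
central character trivial on $\xi$. They are the twists of any one of them by the
characters $\zeta^{\deg \det}$, $\zeta^n = 1$. These twists are pairwise
non-isomorphic because $\sigma'$ is geometrically irreducible. Inertia is
unipotent on $\sigma'$, and trivial outside $N$. By local-global compatibility
\cite[Cor.~VII.5]{L2}, the components of $\pi$ have Iwahori-fixed vectors at $N$,
and are unramified elsewhere. So the $\pi^N$ are non-zero, simple and pairwise
non-isomorphic.

Let $\delta_\zeta$ act by $\zeta^d$ on the contribution of $S^d$. A Hecke
operator supported on matrices whose determinant has degree $e$ shifts $d$ by
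$\pm e$, for a fixed sign. Conjugation by $\delta_\zeta$ thus twists the Hecke
action by $\zeta^{\pm \deg \det}$. A non-zero subspace of $W$ stable under (1) and
(2) therefore has all $n$ composition factors, and equals $W$. By Burnside's
theorem, the operators (1) and (2) generate $\End(W)$.

Now decompose $Y \times_L \Fb$ according to the embeddings into $\Fb$ of the
first copy of $F'$. This gives a decomposition
\[
\Omega = \bigoplus_{g \in G} \Omega_g \; .
\]
The summands are stable under $\Gamma'$, and permuted simply transitively by
$\Gamma/\Gamma'$. By Frobenius reciprocity in the second variable,
\[
\Omega_1 = \Hom_{\Pi_2 \cap \Pi'} \bigl( \sigma'^\vee , H'(Y) \bigr) \; .
\]
By Theorem~\ref{4D}, the only constituent of $H'(Y)$ with second factor
$\sigma'^\vee$ is $\sigma' \boxtimes \sigma'^\vee$. Hence
$\Omega_1 = \sigma' \otimes W$. The representation $\Omega$ is induced from
$\Omega_1$. It thus has $\sigma$ as a direct factor, and
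\[
\End_\Gamma(\Omega) = \bigoplus_{g \in G} \Hom_{\Gamma'}(\Omega_1,\Omega_g) \; .
\]
We have seen that the summand $\End_{\Gamma'}(\Omega_1) = \End(W)$ lies in the
image of $\CA \otimes \Ql$. The operators (3) are $\Gamma$-linear automorphisms
of $\Omega$. They cover the action of $G$ on the first copy of $F'$, so they
permute the $\Omega_g$ simply transitively. Composing them with $\End(W)$, we
obtain all the other summands.
\end{Proof}

\begin{Proofof}{Theorem~\ref{3Main1}}
By Clifford theory, $\sigma$ is induced from a geometrically irreducible
representation $\sigma_1$ of $\Gal(\Fb/Fk_a)$, for some $a$. By class field
theory, $\det \sigma_1$ is the product of a character of finite order and some
$c^{\deg}$. The restriction of $\det \sigma$ to $Fk_a$ is then $(c^a)^{\deg}$ up
to a character of finite order, so $c$ is a root of unity. A motive over $Fk_a$
realizing $\sigma_1$, when regarded over $F$, realizes $\sigma$. We may thus
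assume that $\sigma$ is geometrically irreducible. If its dimension $n$ is one,
it has finite image, and is realized by an Artin motive.

So let $n \ge 2$, and use the constructions above. The isomorphism $\psi$ induces
a $\Gamma$-linear automorphism $\psi_\Omega$ of $\Omega$. Let $\varepsilon$ be a
$\Gamma$-linear projector of $\Omega$ onto one copy of $\sigma$. By
Proposition~\ref{4F} and the density of $\Qb$ in $\Ql$, there are elements
$\alpha \in \CA$ with $\alpha \psi_\Omega$ arbitrarily close to $\varepsilon$.
Write $\Omega = \bigoplus_A A \otimes W_A$, where $A$ runs through the irreducible
representations of $\Gamma$. On $\bigoplus_A W_A$, the projector $\varepsilon$
has rank one, and its image lies in $W_\sigma$. By continuity of roots, we can
choose $\alpha$ such that $\alpha \psi_\Omega$ has exactly one unit eigenvalue on
$\bigoplus_A W_A$, counted with multiplicity, and such that it occurs on
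$W_\sigma$.

Take $\Psi$ as in Lemma~\ref{4E}, and put $\Phi := h^* \Psi h_*$. Then
$\Phi_\Omega$ equals $\alpha \psi_\Omega$ on the direct factor $\Omega$ of
$\Omega(X)$, and vanishes on a complement. So Assumption~\ref{2C}~(ii) holds with
$A_0 \cong \sigma$. The image of $\Phi$ lies in $h^* H(Y)$. By Theorem~\ref{4D},
$H(Y)$ is induced from a sum of external products of arithmetic representations
of $\Gamma'$. This gives Assumption~\ref{2C}~(i).

By Theorem~\ref{2Main}, there is a Grothendieck motive $M$ over $F$ such that
$H_\lambda(M) \cong \sigma$ on $\Gamma$. By Schur's lemma,
\[
H_\lambda(M) \cong \sigma \otimes \beta^{\deg}
\]
for some unit $\beta$. For almost all $x$, the number $\beta^{n \deg x}$ is, up
to a root of unity, a product of eigenvalues of the Frobenius at $x$ on
$H_\lambda(M)$. Being irreducible, $H_\lambda(M)$ is concentrated in one degree,
so these eigenvalues are Weil numbers of one and the same weight. Hence $\beta$
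and $\beta^{-1}$ are Weil $q$-numbers. Define $M(\sigma)$ as the tensor product
of $M$ and the motive attached to $\beta^{-1}$ by Lemma~\ref{4A}.

Its $\lambda$-adic realization is $\sigma$. This has weight zero, so it lies in
degree zero. By Lemma~\ref{2B}~(a), the other realizations lie in degree zero as
well, and have the same Frobenius polynomials as $\sigma$ almost everywhere.
Their semisimplifications are thus the companions of $\sigma$, which are
irreducible.
\end{Proofof}

\begin{Proofof}{Theorem~\ref{3Main2}}
The condition is necessary by Deligne's theorem. For the converse, we may assume
that the representation is irreducible, of dimension $n$. Write it as
$\sigma \otimes \beta^{\deg}$, with $\det \sigma$ of finite order. By
Theorem~\ref{3Main1}, the Frobenius eigenvalues of $\sigma$ are Weil numbers of
weight zero. The hypothesis then shows that $\beta^{\deg x}$ is a Weil
$q^{\deg x}$-number for almost all $x$. So $\beta$ is a Weil $q$-number. Take the
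tensor product of $M(\sigma)$ and the motive of Lemma~\ref{4A}.
\end{Proofof}

\end{document}
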